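\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{numba}[thm]{\!\!}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\MK}{{\mathcal{MK}}_\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\begin{document}
\begin{center}
{\Large\bf Topological groups modelled on Silva spaces\\[2mm]
are retracts of Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
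\end{center}

\noindent{\bf Abstract.}
Let $\Gamma$ be a topological group with countably many components which is locally homeomorphic to a Silva space. We show that some semidirect product $N\rtimes\Gamma$ with $N$ contractible is a Lie group. In fact, we determine the retracts, the closed subgroups and the quotients of Lie groups modelled on Silva spaces. Each class is described by a condition on the underlying topological space alone. As an application, continuous homomorphisms into complex analytic Lie groups need not be smooth, even if their modulus of continuity is arbitrarily close to a H\"older modulus.

\section*{Introduction}
In finite dimensions, two theorems govern the relation between topological groups and Lie groups. Continuous homomorphisms between Lie groups are smooth, and a topological group which is a topological manifold is a Lie group. The latter is the solution of Hilbert's fifth problem by Gleason, Montgomery and Zippin (see \cite{MaZ}).

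Milnor \cite{Mil} asked whether the first theorem holds for Lie groups modelled on complete locally convex spaces. The answer is positive for locally exponential groups \cite[Thm.\,7.2.4]{GaN}, and Gl\"ockner \cite{HOE} proved that H\"older continuous homomorphisms are always smooth. Infinite-dimensional versions of the second theorem have needed assumptions on the group law. Birkhoff \cite{Bir} and Enflo \cite{Enf} require some differentiability, while Hofmann and Neeb \cite{HaN} treat pro-Lie groups. Meanwhile, large classes of groups are known to be infinite-dimensional topological manifolds \cite{DaT}, \cite{Zar}.

We study both questions for Lie groups modelled on Silva spaces, that is, on direct limits of sequences of Banach spaces with compact bonding maps. These groups include direct limits of finite-dimensional Lie groups, groups of analytic germs and groups of real analytic diffeomorphisms. The non-regular BCH-Lie group recently found by Han and Saluta \cite{HaS} is also of this kind. By a {\em Silva--Lie group\/} we mean a real Lie group modelled on a Silva space which has countably many components. An {\em $\MK$-space\/} is a direct limit of an ascending sequence of compact metrizable spaces, and an {\em ANE\/} is an absolute neighbourhood extensor for compact metrizable spaces.\\[3mm]
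{\bf Main Theorem.} {\em Let $\Gamma$ be a Hausdorff topological group.
\begin{itemize}
\item[\rm(a)] There are a Silva--Lie group $H$ and continuous homomorphisms $i\colon\Gamma\to H$ and $\pi\colon H\to\Gamma$ with $\pi\circ i=\id$ if and only if $\Gamma$ is an $\MK$-space and an ANE. In this case, $\ker\pi$ can be chosen contractible.
\item[\rm(b)] $\Gamma$ is isomorphic to a closed subgroup of a Silva--Lie group $H$ if and only if $\Gamma$ is an $\MK$-space. In this case, $H$ can be chosen as a complex Lie group which is biholomorphic to a Silva space.
\item[\rm(c)] $\Gamma$ is isomorphic to a quotient of a Silva--Lie group if and only if $\Gamma$ is an $\MK$-space in which every compact set is covered by finitely many continuous images of $[0,1]$.
\end{itemize}}
\noindent
None of the three conditions involves the group law. Since manifolds are ANEs, part~(a) solves Hilbert's fifth problem for Silva spaces up to a contractible factor.\\[3mm]
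{\bf Corollary.} {\em If a Hausdorff topological group $\Gamma$ has countably many components and is locally homeomorphic to a Silva space, then some topological semidirect product $N\rtimes\Gamma$ with $N$ contractible is a Silva--Lie group.}\\[3mm]
The factor $N$ cannot be omitted. The classifying space $B(\Z/2)=\R P^\infty$ is a topological group of exponent~$2$ (see \cite{Mgr}). It is not a Lie group, because squaring in a Lie group has differential $2\cdot\id$ at the identity. Nor can Silva spaces be replaced with Hilbert spaces in the hypothesis (Proposition~\ref{homeo}). Part~(a) also applies to all groups which are countable CW complexes, and to ind-algebraic groups such as $\SL_n(\C[t])$ with the direct limit topology.

The construction also answers Milnor's question negatively, even for complex analytic targets. It shows that the H\"older condition in \cite{HOE} cannot be relaxed to any modulus of continuity which dominates all powers~$t^\alpha$. Here the target may be modelled on a Silva space or on a Fr\'echet space (Theorem~\ref{milnor}). We make no claim that the groups constructed below are regular in Milnor's sense.\\[3mm]
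{\bf A guiding example.}
Let $A_1$ be the algebra of complex sequences $(a_n)_{n\in\Z}$ which grow at most like a power of $\log|n|$. It is a Silva space, and $\xi(t):=(e^{int})_{n\in\Z}$ is a continuous one-parameter group in $A_1$. It is not differentiable, as $(in)_{n\in\Z}\notin A_1$. This is no counterexample yet, since the unit group of $A_1$ is not open.

Put $G_1:=\xi(\R)$. We embed the whole vector space $A_1$, holomorphically and non-linearly, in a group $G_2$ of units of another Silva algebra $A_2$, in such a way that the embedding is a homomorphism on~$G_1$. Repetition gives a chain
\[
G_1\sub A_1\sub G_2\sub A_2\sub G_3\sub\cdots .
\]
Its union $H$ is a group, being the union of the $G_j$. Each $A_j$ sits in $A_{j+1}$ as a graph, which can be straightened. So $H$ is also a direct limit of Silva spaces, and its group law is holomorphic. The curve $\xi$ remains non-differentiable in~$H$.

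For part~(a), a homomorphism $G_j\to\Gamma$ must be carried along the chain. We extend it to a continuous map on a neighbourhood $U_j$ of $G_j$ in $A_j$. The main work is to arrange that $G_{j+1}$ is {\em freely\/} generated by $U_j$ over $G_j$, algebraically and topologically. The continuous map then becomes a continuous homomorphism on $G_{j+1}$.\\[3mm]
{\bf Sources of the methods.}
The algebras in Section~\ref{secalg} are modelled on the Arens--Eells space \cite{AaE} and on the free convenient vector spaces of Fr\"olicher and Kriegl \cite{FaK}. Lemma~\ref{white} combines Whitehead's lemma with the Eilenberg swindle, as in Kuiper's work \cite{Kui}. Lemma~\ref{inj} adapts Schreier's proof that free groups are residually finite. The idea of turning a neighbourhood retract into a manifold by adding a factor is familiar from Toru\'nczyk's theorem \cite{Tor}. Lemma~\ref{bdd} is a variant of results of Colombeau and Mujica \cite{CaM}.\\[3mm]
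{\bf Plan of the article.}
Section~\ref{secbase} collects facts on Silva spaces. In Section~\ref{secalg}, we embed $\MK$-groups in Silva algebras. Section~\ref{secext} provides one link of the chain, and Section~\ref{secmain} contains the proof of the Main Theorem. Fr\'echet--Lie groups and Milnor's question are discussed in Section~\ref{secfre}.

\section{Silva spaces and extensors}\label{secbase}
All spaces are Hausdorff, $\K\in\{\R,\C\}$, and $E^*$ is the strong dual of~$E$. The lemmas of this section are proved in Appendix~\ref{secapp}.

\begin{numba}
If $X$ is the topological direct limit of compact metrizable subsets $K_1\sub K_2\sub\cdots$, we call $(K_n)$ an {\em exhaustion\/} of the $\MK$-space~$X$. Every compact subset of $X$ then lies in some $K_n$. Openness, closedness and continuity can be tested on the sets~$K_n$. The class of $\MK$-spaces is stable under finite products and passage to open or closed subsets, and its members are normal (see \cite{FaT}).
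\end{numba}

\begin{numba}\label{silva}
A {\em Silva space\/} is a locally convex direct limit $E$ of Banach spaces $E_1\sub E_2\sub\cdots$ (the {\em steps\/}) with compact inclusion maps. Equivalently, $E$ is the strong dual of a Fr\'echet--Schwartz space. It is complete, reflexive, bornological and an $\MK$-space, and it is the direct limit of its steps as a topological space. Every bounded subset of $E$ is relatively compact in some step. Closed subspaces, finite products and countable direct sums of Silva spaces are Silva spaces. See \cite{Flo} and \cite[\S9]{DIR}.
\end{numba}

\begin{numba}\label{curves}
{\em Smooth\/} means $C^\infty_\K$ in the sense of \cite{HOE}: the map and all of its iterated directional derivatives $d^kf\colon U\times E^k\to F$ are continuous. For $\K=\C$, this is complex analyticity. A {\em curve\/} is a map defined on an open subset of~$\K$. Let $E$ be a Silva space. We use two facts, for which we refer to \cite[2.14, 4.11 and \S7]{KaM}.
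\begin{itemize}
\item[(a)] A map $f$ from an open set $U\sub E$ to a complete locally convex space $F$ is smooth if and only if $\ell\circ f\circ c$ is smooth for all $\ell\in F^*$ and all smooth curves $c$ in~$U$.
\item[(b)] If $\K=\R$, a subset of $E$ is open if and only if its preimage under every smooth curve is open.
\end{itemize}
\end{numba}

We give the space $C^\infty(U)$ of smooth $\K$-valued functions the topology of uniform convergence of each $d^kf$ on compact sets.

\begin{la}\label{FS}
Let $U$ and $V$ be open subsets of Silva spaces. Then $C^\infty(U)$ is a Fr\'echet--Schwartz space. For $g\in C^\infty(V\times U)$, the map $V\to C^\infty(U)$, $z\mapsto g(z,\cdot)$ is smooth.
\end{la}

\begin{la}\label{bump}
Let $C$ be a closed subset of a real Silva space $E$, and $a\in E\setminus C$. There is a smooth function $\beta\colon E\to\R$ with $\beta(a)=1$ and $\beta|_C=0$.
\end{la}

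\begin{numba}\label{ANE}
A space $Y$ is an {\em ANE\/} if every continuous map to $Y$ from a closed subset of a compact metrizable space extends continuously to a neighbourhood. Retracts of ANEs are ANEs. Topological manifolds modelled on locally convex spaces are ANEs, by theorems of Dugundji and Hanner (see \cite[Ch.\,II]{Hu}), and so are CW complexes \cite{Dug}.
\end{numba}

\begin{la}\label{extend}
Let $Z$ be a closed subset of an $\MK$-space and $Y$ be an ANE. Every continuous map $Z\to Y$ extends continuously to an open neighbourhood of~$Z$.
\end{la}

\begin{la}\label{necess}
Let $H$ be a topological group with countably many components which is locally homeomorphic to a Silva space. Then $H$ is an $\MK$-space and an ANE. Each compact subset of $H$ is covered by finitely many continuous images of $[0,1]$.
\end{la}

\section{Groups inside Silva algebras}\label{secalg}
\begin{defn}
A {\em Silva algebra\/} is an associative algebra with $1\neq0$ which is a Silva space and has a continuous multiplication. A {\em pair\/} $(A,G)$ consists of a Silva algebra $A$ and a subgroup $G\sub A^\times$ such that inversion on $G$ is the restriction of a continuous linear map $\iota\colon A\to A$. The pair is {\em closed\/} if $G$ is closed in~$A$.
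\end{defn}

\begin{defn}
Let $X$ be a group. Let $\cF$ be a Fr\'echet--Schwartz space of $\K$-valued functions on $X$ which contains the constants and on which all point evaluations $\delta_x$ are continuous. We call $\cF$ {\em stable\/} if, for all $f\in\cF$, $x\in X$ and $\nu\in\cF^*$, it contains the functions
\[
f_x\colon y\mapsto f(xy),\qquad \check f\colon y\mapsto f(y^{-1}),\qquad R_\nu f\colon y\mapsto\nu(f_y).
\]
\end{defn}

\begin{la}\label{conv}
If $\cF$ is stable, then $(\mu\nu)(f):=\mu(R_\nu f)$ makes $A:=\cF^*$ a Silva algebra. The map $\delta\colon X\to A^\times$ is a homomorphism, and $(A,\delta(X))$ is a pair.
\end{la}
\begin{proof}
Point evaluations are continuous, so the maps $f\mapsto f_x$ and $f\mapsto\check f$ have closed graphs and are continuous. The same then follows for $f\mapsto R_\nu f$. Hence $\mu\nu\in A$, and $\mu\mapsto\mu\nu$ is continuous.

For fixed $f$, the map $A\to\cF$, $\nu\mapsto R_\nu f$ has a closed graph. It is thus continuous on each step, and hence continuous. So $\nu\mapsto\mu\nu$ is weakly continuous, and therefore continuous, as $A$ is bornological. Being separately continuous, the product is continuous on each product of Banach steps, and thus on $A\times A$ by {\bf\ref{silva}}.

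We have $\delta_x\delta_y=\delta_{xy}$. The $\delta_x$ span a dense subspace, because $A^*=\cF$. So the product is associative with unit~$\delta_1$. For $\iota$, take the transpose of $f\mapsto\check f$.
\end{proof}

\begin{la}\label{proper}
Let $\cF$ be stable, and let $X$ be the union of subsets $X_1\sub X_2\sub\cdots$ such that:
\begin{itemize}
\item[\rm(a)] each $\delta(X_n)$ is compact in $\cF^*$;
\item[\rm(b)] for $x\notin X_n$, some $f\in\cF$ vanishes on $X_n$ but not at $x$;
\item[\rm(c)] if $f_n\in\cF$ and $f_n|_{X_n}=0$ for all $n$, then the pointwise sum $\sum_nf_n$ lies in $\cF$.
\end{itemize}
Then $\delta(X)$ is closed in $\cF^*$, and the sets $\delta(X_n)$ form an exhaustion of it.
\end{la}
\begin{proof}
It suffices to show that each bounded subset of $\delta(X)$ lies in some $\delta(X_n)$; then $\delta(X)$ meets every compact set in a compact set. If this fails, there are $n_1<n_2<\cdots$ and $x_k\in X_{n_{k+1}}\setminus X_{n_k}$ such that $(\delta_{x_k})$ is bounded. By (b), we can successively choose $f_k\in\cF$ vanishing on $X_{n_k}$ with $|\sum_{l\leq k}f_l(x_k)|\geq k$. Then $f:=\sum_kf_k$ lies in $\cF$ and $|f(x_k)|\geq k$ for all $k$, a contradiction.
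\end{proof}

\begin{prop}\label{start}
Let $\Gamma$ be a topological group which is an $\MK$-space. Over either field, there is a closed pair $(A,G)$ with $G\cong\Gamma$ as a topological group.
\end{prop}
\begin{proof}
Choose an exhaustion by symmetric sets $K_n\ni1$ with $K_nK_n\sub K_{n+1}$. By Tietze's theorem, countably many continuous functions separate the points of~$\Gamma$. So $\Gamma$ has a continuous metric $d$, which induces the topology of each~$K_n$. Using uniform continuity, choose $t_1>t_2>\cdots>0$ with $t_m\leq2^{-m^2}$ such that, for $x,y,z\in K_m$ with $d(x,y)\leq t_{m+1}$,
\begin{equation}\label{tm}
d(zx,zy),\quad d(xz,yz),\quad d(x^{-1},y^{-1})\ \leq\ t_m .
\end{equation}
For $f\colon\Gamma\to\K$, put
\begin{align*}
o_{n,m}(f)&:=\sup\{|f(x)-f(y)|\colon x,y\in K_n,\ d(x,y)\leq t_m\},\\
\|f\|_n&:=\sup\nolimits_{K_n}|f|+\sup\nolimits_m2^{nm}o_{n,m}(f).
\end{align*}
The functions with $\|f\|_n<\infty$ for all $n$ form a Fr\'echet space $\cF$, which contains all $d$-Lipschitz functions.

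The unit ball of $\|\cdot\|_{n+1}$ is bounded and equicontinuous on $K_n$, hence precompact for uniform convergence on~$K_n$. If $g$ is a difference of two of its elements and $\sup_{K_n}|g|\leq\eta$, then $2^{nm}o_{n,m}(g)\leq\min\{2^{nm+1}\eta,2^{1-m}\}$. The supremum of this bound over $m$ tends to $0$ with~$\eta$. So the ball is precompact for $\|\cdot\|_n$, and $\cF$ is a Schwartz space.

To prove stability, fix $f\in\cF$ and $n\in\N$. There is $C>0$ such that
\begin{equation}\label{osc}
|f(zx)-f(zy)|,\quad|f(xz)-f(yz)|,\quad|f(x^{-1})-f(y^{-1})|\ \leq\ C\,2^{-2nm}
\end{equation}
for all $m$ and all $x,y,z\in K_n$ with $d(x,y)\leq t_m$. Indeed, for $m>n$ these differences are at most $o_{n+1,m-1}(f)\leq2^{-2n(m-1)}\|f\|_{2n}$ by (\ref{tm}), and for $m\leq n$ we use that $f$ is bounded on $K_{n+1}$. It follows that $\check f$ and all $f_z$ lie in~$\cF$.

Now let $x,y\in K_n$ with $d(x,y)\leq t_m$, and put $D:=f_x-f_y$. By (\ref{osc}), we have $\sup_{K_n}|D|\leq C2^{-2nm}$ and
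\[
o_{n,l}(D)\leq2C\min\{2^{-2nm},2^{-2nl}\}\leq2C\,2^{-nm}2^{-nl}\qquad\mbox{for all $l$.}
\]
Thus $\|D\|_n\leq3C2^{-nm}$. Given $\nu\in\cF^*$, there is $c>0$ with $|\nu|\leq c\|\cdot\|_n$ for all large~$n$. For these $n$, we obtain $o_{n,m}(R_\nu f)\leq3cC2^{-nm}$. Hence $R_\nu f\in\cF$.

The map $\delta\colon\Gamma\to\cF^*$ is injective. It is continuous on each $K_n$, since $o_{n,m}(f)\leq2^{-m}\|f\|_n$. Lemma~\ref{proper} applies with $X_n:=K_n$: for (b) use $d(\cdot,K_n)$, and for (c) note that the sum is finite on each~$K_n$. So $\delta$ is a homeomorphism onto a closed subset, and Lemma~\ref{conv} completes the proof.
\end{proof}

\section{Adjoining a neighbourhood to a group}\label{secext}
The goal of this section is the following result.

\begin{prop}\label{step}
Let $(A,G)$ be a pair and $U\sub A$ be an open set containing~$G$. There are a pair $(A',G')$, a smooth map $\sigma\colon U\to A'$ and a continuous linear map $\Lambda\colon A'\to A$ such that:
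\begin{itemize}
\item[\rm(a)] $\sigma(U)\sub G'$, and $\sigma|_G$ is a homomorphism.
\item[\rm(b)] $\Lambda\circ\sigma=\id_U$.
\item[\rm(c)] If $\K=\R$ and $(A,G)$ is closed, then $(A',G')$ is closed and has the following property. For every continuous map $r$ from $U$ to a topological group $\Gamma$ such that $r|_G$ is a homomorphism, there is a continuous homomorphism $\pi'\colon G'\to\Gamma$ with $\pi'\circ\sigma=r$.
\end{itemize}
\end{prop}

If $F$ is a Silva space, we call a map $u\colon U\to\GL(F)$ a {\em smooth family\/} if both maps $U\times F\to F$, $(a,v)\mapsto u(a)^{\pm1}v$ are smooth.

\begin{la}\label{white}
Let $F:=\bigoplus_{k\geq0}A$. There is a smooth family $w\colon A\to\GL(F)$ with $w(g)=\diag(g,1,1,\ldots)$ for all $g\in G$.
\end{la}
\begin{proof}
For $a\in A$, the matrix
\[
W(a):=\begin{pmatrix}1&a\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\iota(a)&1\end{pmatrix}
\begin{pmatrix}1&a\\0&1\end{pmatrix}
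\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
is invertible, and $W(g)=\diag(g,g^{-1})$ for $g\in G$. Put
\[
w(a):=\diag(W(a),W(a),\ldots)\cdot\diag(1,W(a),W(a),\ldots).
\]
For $g\in G$, this is $\diag(g,g^{-1},g,\ldots)\diag(1,g,g^{-1},\ldots)=\diag(g,1,1,\ldots)$. The maps $(a,v)\mapsto w(a)^{\pm1}v$ are continuous polynomials on each $A\times A^n$. A smooth curve in $F$ lies locally in some $A^n$, so they are smooth by {\bf\ref{curves}}.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{step}.}
Let $X$ be the free product of $G$ and the free group on the set $U\setminus G$, and let $s\colon U\to X$ be the natural map. Any map from $U$ to a group which is a homomorphism on $G$ induces a homomorphism on $X$; we denote it by the same letter. For $n\in\N$ and $e\in\{\pm1\}^n$, define
\[
s_e\colon U^n\to X,\qquad s_e(a_1,\ldots,a_n):=s(a_1)^{e_1}\cdots s(a_n)^{e_n}.
\]
Let $\cF$ be the space of all $f\colon X\to\K$ such that every $f\circ s_e$ is smooth. We regard $\cF$ as a subspace of the countable product of the spaces $C^\infty(U^n)$ indexed by these~$e$. It is defined by equalities between point values, so it is closed. By Lemma~\ref{FS}, $\cF$ is a Fr\'echet--Schwartz space.

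For $f\in\cF$, it is clear that $\check f$ and all $f_x$ belong to~$\cF$. The functions $(z,z')\mapsto f(s_e(z)s_{e'}(z'))$ are smooth. By Lemma~\ref{FS}, $z\mapsto f_{s_e(z)}$ is therefore a smooth map $U^n\to\cF$, whence $R_\nu f\in\cF$ for all $\nu\in\cF^*$. Thus $\cF$ is stable. We put
\[
A':=\cF^*,\qquad G':=\delta(X),\qquad\sigma:=\delta\circ s .
\]
As $(A')^*=\cF$, all maps $\delta\circ s_e$ are smooth by {\bf\ref{curves}}. In particular $\sigma$ is smooth, and (a) holds.

For (b), let $\lambda_0(x)\in A$ be the component of index $0$ of $w(x)(1,0,0,\ldots)$, for $x\in X$. Then $\lambda_0(g)=g$ for $g\in G$. Hence there is a homomorphism $\lambda_1\colon X\to(A,+)$ with $\lambda_1(s(a))=a-\lambda_0(s(a))$ for all $a\in U$. The map $\lambda:=\lambda_0+\lambda_1$ satisfies $\lambda\circ s=\id_U$, and every $\lambda\circ s_e$ is smooth. The linear map $A^*\to\cF$, $\ell\mapsto\ell\circ\lambda$ between Fr\'echet spaces has a closed graph. Its transpose is a continuous linear map $\Lambda\colon A'\to A$ with $\Lambda\circ\delta=\lambda$. This proves (b).

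From now on, let $\K=\R$ and let $G$ be closed in~$A$.

\begin{la}\label{inj}
The homomorphism $\delta\colon X\to G'$ is injective.
\end{la}
\begin{proof}
Given $1\neq x\in X$, we need $f\in\cF$ with $f(x)\neq f(1)$. For $x\in G$, use that $\lambda(x)=x$. Otherwise, write $x$ as a reduced word
\[
x=g_n\,s(a_n)^{e_n}\,g_{n-1}\cdots g_1\,s(a_1)^{e_1}\,g_0
\]
with $n\geq1$, $g_i\in G$, $a_i\in U\setminus G$ and $e_i=\pm1$. Here ``reduced'' means that there is no $i\in\{1,\ldots,n-1\}$ with $g_i=1$, $a_{i+1}=a_i$ and $e_{i+1}=-e_i$.

Let $w$ act diagonally on $V:=F^{n+1}$. For $0\leq i\leq n$, let $v_i$ be the vector $(1,1,0,0,\ldots)$ in the $i$th copy of $F$, and put $v_i':=w(g_i)v_i$. Then $v_i'=v_i$ if and only if $g_i=1$. Apart from these repetitions, the vectors $v_0,v_0',\ldots,v_n,v_n'$ are linearly independent.

We want operators $T_a$, for $a\in P:=\{a_1,\ldots,a_n\}$, such that
\begin{equation}\label{presc}
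T_{a_i}v_{i-1}'=v_i\quad\mbox{if $e_i=1$},\qquad\quad T_{a_i}v_i=v_{i-1}'\quad\mbox{if $e_i=-1$}.
\end{equation}
For fixed $a$, these are conditions $T_ap_k=q_k$ for $k=1,\ldots,m$, say. If two of the $p_k$, or two of the $q_k$, were equal, there would be an index $i$ with $v_i=v_i'$, $a_i=a_{i+1}=a$ and $e_{i+1}=-e_i$. This is excluded. So both $(p_k)$ and $(w(a)^{-1}q_k)$ are linearly independent families.

Choose a finite-dimensional subspace $V_a\sub V$ of dimension greater than $m$ which contains both families. As $\SL(V_a)$ is connected, there is a smooth curve $S_a\colon\R\to\SL(V_a)$ with $S_a(0)=\id$ and $S_a(1)p_k=w(a)^{-1}q_k$ for all~$k$. Extend $S_a(t)$ by the identity on a closed complement of~$V_a$. Lemma~\ref{bump} gives a smooth function $\beta_a$ on $A$ which is $1$ at $a$ and vanishes on $G\cup(P\setminus\{a\})$. For any fixed order of the factors,
\[
u(b):=w(b)\prod_{a\in P}S_a(\beta_a(b))\qquad(b\in U)
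\]
is a smooth family. It agrees with $w$ on $G$, and the operators $T_a:=u(a)$ satisfy (\ref{presc}). The induced representation of $X$ therefore satisfies $u(x)v_0=v_n'\neq v_0$. Its coefficients $y\mapsto\ell(u(y)v_0)$, for $\ell\in V^*$, belong to $\cF$, and one of them separates $x$ from~$1$.
\end{proof}

To prove (c), let $(L_n)$ be an exhaustion of $U$. Let $X_n$ be the union of the sets $s_e(L_n^m)$ with $m\leq n$ and $e\in\{\pm1\}^m$. We check the hypotheses of Lemma~\ref{proper}. The set $\delta(X_n)$ is compact. If $x\notin X_n$, then $\delta_x\notin\delta(X_n)$ by Lemma~\ref{inj}. So Lemma~\ref{bump} gives a smooth function $\beta$ on $A'$ which vanishes on $\delta(X_n)$ but not at $\delta_x$, and $\beta\circ\delta\in\cF$. Finally, a smooth curve in $U^m$ is locally mapped into some $X_n$ by~$s_e$. Along it, a sum as in Lemma~\ref{proper}\,(c) is locally finite, so the sum lies in $\cF$ by {\bf\ref{curves}}.

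Hence $G'$ is closed in $A'$, with exhaustion $(\delta(X_n))$. Given $r$, Lemma~\ref{inj} yields a homomorphism $\pi'\colon G'\to\Gamma$ with $\pi'\circ\sigma=r$. Each $\pi'\circ\delta\circ s_e$ is continuous, and $\delta(X_n)$ is a quotient of a finite disjoint union of compact spaces $L_n^m$. So $\pi'$ is continuous on each $\delta(X_n)$, and hence continuous.\hfill$\Box$

\section{Groups which are manifolds are retracts of Lie groups}\label{secmain}
We first pass to the limit of a chain as in the Introduction. Let $(A_j,G_j)$ be pairs and $U_j\sub A_j$ be open sets containing $G_j$, for $j\in\N$. Let $\sigma_j\colon U_j\to A_{j+1}$ be smooth maps and $\Lambda_j\colon A_{j+1}\to A_j$ be continuous linear maps which satisfy (a) and (b) of Proposition~\ref{step}. Since the $\sigma_j$ are injective, we may regard them as inclusions of sets,
\[
G_1\sub U_1\sub G_2\sub U_2\sub\cdots .
\]
The union $H$ is a group. Each $U_j$ keeps the manifold structure it has as an open subset of~$A_j$. Put $Y_j:=\ker\Lambda_j$, and consider the Silva space $E:=A_1\oplus\bigoplus_jY_j$.

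\begin{prop}\label{tower}
Assume that $\K=\R$, or that $U_j=A_j$ for all~$j$. Then $H$ admits the structure of a Lie group over $\K$ modelled on $E$, such that:
\begin{itemize}
\item[\rm(a)] Each inclusion $U_j\to H$ is smooth.
\item[\rm(b)] Every continuous map from a compact space to $H$ is a continuous map into some~$U_j$.
\item[\rm(c)] If $U_j=A_j$ for all $j$, there is a diffeomorphism $H\to E$ which is the identity on~$A_1$.
\end{itemize}
\end{prop}
\begin{proof}
Put $O_1:=U_1$ and $O_{j+1}:=U_{j+1}\cap\Lambda_j^{-1}(O_j)$. These sets are open, and $\sigma_j^{-1}(O_{j+1})=O_j$. So $O:=\bigcup_jO_j$ contains $1$ and satisfies $O\cap U_j=O_j$.

Let $E_j:=A_1\oplus Y_1\oplus\cdots\oplus Y_{j-1}$. We define diffeomorphisms $\phi_j$ from $O_j$ onto open subsets of $E_j$ by $\phi_1:=\id$ and
\[
\phi_{j+1}(y):=\big(\phi_j(\Lambda_jy),\ y-\sigma_j(\Lambda_jy)\big).
\]
Indeed, this formula defines a diffeomorphism $\Lambda_j^{-1}(O_j)\to\phi_j(O_j)\times Y_j$, with inverse $(z,k)\mapsto\sigma_j(\phi_j^{-1}(z))+k$. We have $\phi_{j+1}\circ\sigma_j=(\phi_j,0)$ on $O_j$, and $\phi_{j+1}(O_{j+1})\cap E_j=\phi_j(O_j)$. So the $\phi_j$ combine to a bijection $\phi$ from $O$ onto a set $\Omega\sub E$ with $\Omega\cap E_j=\phi_j(O_j)$. Every compact subset of $E$ lies in some $E_j$, whence $\Omega$ is open.

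Call a curve in $H$ {\em admissible\/} if it is locally a smooth curve in some~$U_j$. We make three observations.
\begin{itemize}
\item[(i)] Products and inverses of admissible curves are admissible. Indeed, the group operations restrict to the smooth maps $(a,b)\mapsto\sigma_j(a)\sigma_j(b)$ and $a\mapsto\iota(\sigma_j(a))$ from $U_j\times U_j$ and $U_j$ to $U_{j+1}$.
\item[(ii)] If $c$ is admissible, then $c^{-1}(O)$ is open, because $O\cap U_j=O_j$.
\item[(iii)] A curve $c$ in $O$ is admissible if and only if $\phi\circ c$ is smooth, because smooth curves in $E$ lie locally in some~$E_j$.
\end{itemize}

If all $U_j=A_j$, then $O=H$ and $\Omega=E$. We take $\phi$ as a global chart. The group operations and the inclusions $U_j\to H$ are smooth by (i), (iii) and {\bf\ref{curves}}\,(a). This gives (c).

If $\K=\R$, we use the charts $hO\to\Omega$, $x\mapsto\phi(h^{-1}x)$ for $h\in H$. The sets $\phi(O\cap hO)$ are open by (i)--(iii) and {\bf\ref{curves}}\,(b). The chart changes preserve smooth curves and hence are smooth. We obtain a manifold structure whose smooth curves are the admissible ones. By {\bf\ref{curves}}, a map from an open subset of a Silva space to $H$ which preserves smooth curves is continuous and smooth. This applies to the group operations, read in charts, and to the inclusions $U_j\to H$. Being a topological group with closed points, $H$ is Hausdorff.

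For (b), let $f\colon K\to H$ be continuous with $K$ compact. Each point of $K$ has a compact neighbourhood $K'$ with $f(K')\sub hO$ for some~$h$. For large $j$, we have $h\in U_j$ and $\phi(h^{-1}f(K'))\sub E_j$. Then $h^{-1}f|_{K'}$ is continuous into $U_j$, and $f|_{K'}$ is continuous into $U_{j+1}$. Finitely many sets $K'$ cover~$K$.
\end{proof}

By (a), the group $H$ is $\sigma$-compact, so it is a Silva--Lie group. By (b) and Lemma~\ref{necess}, a map on $H$ is continuous if it is continuous on each~$U_j$.

\begin{thm}\label{retract}
Let $\Gamma$ be a topological group which is an $\MK$-space and an ANE. There are a Silva--Lie group $H$ and continuous homomorphisms $i\colon\Gamma\to H$ and $\pi\colon H\to\Gamma$ such that $\pi\circ i=\id$ and $N:=\ker\pi$ is contractible. In particular, $H\cong N\rtimes\Gamma$ as a topological group.
\end{thm}
\begin{proof}
Let $\K=\R$. We recursively construct closed pairs $(B_j,G_j)$ and continuous homomorphisms $\pi_j\colon G_j\to\Gamma$. Proposition~\ref{start} provides $(B_1,G_1)$ and an isomorphism~$\pi_1$.

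Given $(B_j,G_j)$ and $\pi_j$, let $A_j$ be the product algebra $B_j\times\R$. Identifying $G_j$ with $G_j\times\{1\}$, we obtain a closed pair $(A_j,G_j)$. The set
\[
C_j:=(\ker\pi_j\times[0,1])\cup(B_j\times\{0\})
\]
is contractible and closed in $A_j$, and $C_j\cap G_j=\ker\pi_j$. The map $G_j\cup C_j\to\Gamma$ which is $\pi_j$ on $G_j$ and $1$ on $C_j$ is therefore continuous. By Lemma~\ref{extend}, it extends to a continuous map $r_j\colon U_j\to\Gamma$ on an open set $U_j\sub A_j$.

Apply Proposition~\ref{step} to $(A_j,G_j)$, $U_j$ and $r_j$. Let $(B_{j+1},G_{j+1}):=(A',G')$ and $\pi_{j+1}:=\pi'$, and put $\sigma_j(a):=(\sigma(a),1)$ and $\Lambda_j(b,t):=\Lambda(b)$. This completes the recursion.

Let $H$ be the Silva--Lie group given by Proposition~\ref{tower}. Since $\pi_{j+1}\circ\sigma_j=r_j$ and $r_j|_{G_j}=\pi_j$, the $\pi_j$ combine to a homomorphism $\pi\colon H\to\Gamma$ with $\pi|_{U_j}=r_j$. So $\pi$ is continuous. The map $i:=\pi_1^{-1}\colon\Gamma\to G_1\sub H$ is a continuous homomorphism with $\pi\circ i=\id$.

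It remains to contract~$N$. By Proposition~\ref{tower}\,(b), a continuous map from a compact space to $N$ is continuous into some $U_{j-1}$, and hence into $\ker\pi_j\sub C_j$. The contractible set $C_j$ maps continuously into $N$, so the map is null-homotopic in~$N$. Moreover, $h\mapsto h\,i(\pi(h))^{-1}$ is a retraction $H\to N$. By Lemma~\ref{necess}, $N$ is an $\MK$-space and an ANE.

Now let $Z$ be a closed subset of a compact metrizable space $K$, and $f\colon Z\to N$ be continuous. Extend $f$ to a compact neighbourhood $L$ of $Z$, and let $F\colon L\times[0,1]\to N$ be a homotopy from this extension to a constant. Choose a continuous function $\chi\colon K\to[0,1]$ which is $0$ on $Z$ and $1$ outside the interior of~$L$. Then $x\mapsto F(x,\chi(x))$, continued by that constant, extends $f$ to~$K$. Applying this successively to $K_n\times[0,1]$ for an exhaustion $(K_n)$ of $N$, we obtain a homotopy from $\id_N$ to a constant map.
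\end{proof}

\noindent{\bf Proof of the Main Theorem.}
The conditions are necessary by Lemma~\ref{necess}. For (a), note that a retract is closed. For (c), note that a Hausdorff quotient of $H$ is exhausted by the images of an exhaustion of~$H$.

Sufficiency in (a) is Theorem~\ref{retract}. For (b), let $\K=\C$ and take a closed pair $(A_1,G_1)$ with $G_1\cong\Gamma$ from Proposition~\ref{start}. Apply Proposition~\ref{step} repeatedly with $U_j=A_j$. By Proposition~\ref{tower}\,(c), we obtain a complex Lie group $H$ biholomorphic to $E$, in which $A_1$, and hence $G_1$, is a closed subspace.

For (c), the hypothesis gives a continuous map from $T:=\N\times[0,1]$ to $\Gamma$ such that every compact subset of $\Gamma$ lies in the image of a compact set. It extends to a continuous homomorphism on the free topological group $F(T)$. By Hardy's theorem \cite{Har}, the free topological group on a countable CW complex is a countable CW complex. So $F(T)$ is an $\MK$-space and an ANE, and thus a retract of a Silva--Lie group~$H$. Every compact subset of $\Gamma$ lies in the image of a compact set under the continuous homomorphism $H\to F(T)\to\Gamma$. As $\Gamma$ is an $\MK$-space, this homomorphism is a quotient map.\hfill$\Box$\\[3mm]
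The Corollary follows from Theorem~\ref{retract} and Lemma~\ref{necess}.

\section{Fr\'echet--Lie groups and Milnor's question}\label{secfre}
A Silva--Lie group with a global chart can be completed to a Fr\'echet--Lie group. This rests on the following lemma.

\begin{la}\label{bdd}
Let $g$ be a continuous real function on a Silva space $E$. There is a continuous seminorm $p$ on $E$ such that $g$ is bounded on every $p$-ball.
\end{la}
\begin{proof}
Let $(D_n)$ be an exhaustion of $E$ by absolutely convex sets, and $\ve_1:=1$. Given $\ve_1,\ldots,\ve_n$, the set $M_n:=n\sum_{k\leq n}\ve_kD_k$ is compact. Choose an absolutely convex $0$-neighbourhood $W_n$ such that $g$ is bounded on $M_n+W_n$. Then choose $\ve_{n+1}>0$ with $m\,\ve_{n+1}D_{n+1}\sub2^{-n-1}W_m$ for all $m\leq n$.

The absolutely convex set $V:=\bigcup_n\sum_{k\leq n}\ve_kD_k$ absorbs all bounded sets, so it is a $0$-neighbourhood. We have $mV\sub M_m+W_m$ for all~$m$. Let $p$ be the Minkowski functional of~$V$.
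\end{proof}

\begin{prop}\label{complete}
Let $E$ be a Silva space with a smooth group structure, and $q_0$ be a continuous seminorm on~$E$. There is a coarser metrizable locally convex topology on $E$ for which $q_0$ is continuous, such that the group structure extends to a smooth group structure on the completion~$\widehat E$.
\end{prop}
\begin{proof}
Let $\theta(x,y):=xy^{-1}$. For each continuous seminorm $q$ and $k\geq0$, Lemma~\ref{bdd} gives a continuous seminorm $p_{q,k}$ on $E$ such that $q\circ d^k\theta$ is bounded whenever all arguments range in a $p_{q,k}$-ball. Choose a countable, point-separating set $\cQ\ni q_0$ of continuous seminorms which is closed under sums and under all the maps $q\mapsto p_{q,k}$. Let $\widehat E$ be the completion of $(E,\cQ)$.

Let $q\in\cQ$ and $p:=p_{q,k}+p_{q,k+1}$. By multilinearity and the Mean Value Theorem, $d^k\theta$ is Lipschitz from $p$ to $q$ on each product of $p$-balls. So it has a continuous extension $\theta_k$ to the completions. The identity
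\[
\theta_k(z+tv,\cdot)-\theta_k(z,\cdot)=t\int_0^1\theta_{k+1}(z+stv,\cdot,v)\,ds\qquad(t\in\K)
\]
persists by continuity. Hence $\theta_0$ is smooth, with $d^k\theta_0=\theta_k$. The group axioms hold on $\widehat E$ by density.
\end{proof}

\begin{thm}\label{milnor}
Let $\omega\colon\,]0,1]\to\,]0,\infty[$ be a function such that $t^\alpha/\omega(t)$ is bounded for every $\alpha>0$. There are a complex Silva space $E$ with a holomorphic group structure and a continuous, nowhere differentiable homomorphism $\xi\colon\R\to E$ such that
\[
\Big\{\frac{\xi(t)-\xi(s)}{\omega(|t-s|)}\colon\ 0<|t-s|\leq1\Big\}
\]
is bounded in~$E$. The same holds with a complex Fr\'echet space in place of~$E$.
\end{thm}
\begin{proof}
Replacing $\omega(t)$ with $\min\{\omega(t),(1-\log t)^{-1}\}$, we may assume that $\omega(t)\leq(1-\log t)^{-1}$. For $n\in\Z$, put
\[
\rho_n:=\sup_{0<t\leq1}\frac{\min\{1,(1+|n|)t\}}{\omega(t)} .
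\]
Then $1+\log(1+|n|)\leq\rho_n\leq C_\alpha(1+|n|)^\alpha$ for each $\alpha\in\,]0,1]$, with a constant $C_\alpha$. Let $A_1$ be the direct limit, over $k\in\N$, of the Banach spaces of sequences with $\sup_n|a_n|\rho_n^{-k}<\infty$. Since $\rho_n\to\infty$ as $|n|\to\infty$, this is a Silva algebra under pointwise multiplication.

Put $\xi(t):=(e^{int})_{n\in\Z}$. Then $(A_1,\xi(\R))$ is a pair, with $\iota(a)_n:=a_{-n}$. For $0<|t-s|\leq1$, we have
\[
|e^{int}-e^{ins}|\leq2\min\{1,|n|\,|t-s|\}\leq2\rho_n\,\omega(|t-s|).
\]
So the displayed set is bounded in $A_1$, and $\xi$ is continuous. The seminorm $q(a):=\sup_n|a_n|(1+|n|)^{-1/2}$ is continuous on $A_1$, and
\[
q\big(\xi(t+\pi/n)-\xi(t)\big)\geq2(1+n)^{-1/2}\qquad\mbox{for all $t\in\R$ and $n\in\N$.}
\]
Hence the difference quotients of $\xi$ are $q$-unbounded at every point.

Propositions~\ref{step} and~\ref{tower}, with $U_j=A_j$, give a holomorphic group structure on $E=A_1\oplus\bigoplus_jY_j$ for which $\xi$ is a homomorphism. Let $q_0$ be the composition of $q$ with the projection $E\to A_1$. This seminorm shows that $\xi$ is nowhere differentiable in $E$, and also in the Fr\'echet--Lie group $\widehat E$ given by Proposition~\ref{complete}.
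\end{proof}

Finally, we show that the Corollary has no analogue for Hilbert manifolds. The group $\Gamma$ of increasing homeomorphisms of $[0,1]$, with the uniform topology, is homeomorphic to $\ell^2$ (cf.\ \cite{DaT}).

\begin{prop}\label{homeo}
Every continuous homomorphism $\psi$ from this group $\Gamma$ to a Lie group $H$ modelled on a locally convex space is trivial.
\end{prop}
\begin{proof}
Let $B\sub\Gamma$ be an open ball around the identity which $\psi$ maps into a chart domain, and let $f$ be a smooth real function on that domain. Such functions separate points, and $B$ is convex and generates~$\Gamma$. So it suffices to show that $f\circ\psi$ is constant near each $g\in B$.

The function $(x,u,y)\mapsto f(xuyu^{-1})$ is $C^1$ near $(\psi(g),1,1)$. In charts, it is therefore Lipschitz near this point with respect to a continuous seminorm. Hence there is $\ve\in\,]0,1[$ such that
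\[
f(\psi(ghkyk^{-1}))\to f(\psi(gh))\qquad\mbox{as $y\to1$,}
\]
uniformly for $h,k\in\Gamma$ within distance $\ve$ of the identity. If $y$ is supported in an interval of length less than $\ve/2$, then $y=k_ny_nk_n^{-1}$, where $y_n\to1$ and each $k_n$ is supported in an interval of length less than~$\ve$. Thus $f(\psi(ghy))=f(\psi(gh))$ for all such $y$ and~$h$.

Let $h$ be within $\ve/8$ of the identity. For $t\in[0,1]$, let $h_t\in\Gamma$ agree with $h$ on $[0,t]$, agree with the identity on $[\min\{t+\ve/4,1\},1]$, and be affine in between. Then $h_0=1$, $h_1=h$, and each $h_t$ is within $\ve/8$ of the identity. For $t<t'$, the map $h_t^{-1}h_{t'}$ is supported in $[t,t'+\ve/4]$. Passing from $t=0$ to $t=1$ in steps shorter than $\ve/4$, we get $f(\psi(gh))=f(\psi(g))$.
\end{proof}

\appendix
\section{Proofs of the lemmas in Section~\ref{secbase}}\label{secapp}
{\bf Proof of Lemma~\ref{FS}.}
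Let $U$ be open in~$E$. The topology of $C^\infty(U)$ is given by the seminorms
\[
\|f\|_{K,B,k}:=\max_{j\leq k}\ \sup|d^jf(K\times B^j)|
\]
with $K\sub U$ and $B\sub E$ compact, and countably many of them suffice. For a Cauchy sequence $(f_n)$, the limits of the maps $d^jf_n$ are continuous on compact sets, hence continuous. Integration along segments shows that they are the differentials of $\lim f_n$. So $C^\infty(U)$ is a Fr\'echet space.

Given $K$, $B$ and $k$, choose a step $E_m$ in which $K$ and $B$ are compact. The closure $D$ in $E$ of the unit ball of $E_m$ is compact, and $K':=K+\ve D\sub U$ for small $\ve>0$. If $\|f\|_{K',D,k+1}\leq1$, then the maps $d^jf$ with $j\leq k$ are bounded and Lipschitz on $K\times B^j$ for the norm of $E_m$, with constants independent of~$f$. By Ascoli's theorem, these $f$ form a precompact set for $\|\cdot\|_{K,B,k}$. So $C^\infty(U)$ is a Schwartz space.

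For the last assertion, {\bf\ref{curves}} allows us to assume that $V\sub\K$. All mixed differentials of $g$ are continuous. By the Fundamental Theorem of Calculus, their difference quotients with respect to $z$ converge uniformly on compact sets. So $z\mapsto g(z,\cdot)$ is smooth, with derivatives $\partial_z^ng(z,\cdot)$.\hfill$\Box$\\[3mm]
{\bf Proof of Lemma~\ref{bump}.}
If $K,L\sub E$ are disjoint compact sets, there is a continuous linear map $\ell\colon E\to\R^m$ with $0\notin\ell(K-L)$. Hence some smooth function on $E$ is $1$ on $K$ and vanishes near~$L$.

Choose an exhaustion of $E$ with $K_1=\{a\}$, and put $\beta_1:=1$. Suppose that $\beta_n$ is smooth and that $C\cap\supp\beta_n$ misses~$K_n$. Choose a smooth function $f$ which is $1$ on $K_n$ and vanishes near $C\cap\supp\beta_n\cap K_{n+1}$, and put $\beta_{n+1}:=f\beta_n$. Then $C\cap\supp\beta_{n+1}$ misses $K_{n+1}$. The pointwise limit $\beta$ agrees with $\beta_n$ on $K_n$. It is smooth by {\bf\ref{curves}}, and it has the required values.\hfill$\Box$\\[3mm]
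{\bf Proof of Lemma~\ref{extend}.}
Let $f\colon Z\to Y$ be continuous, $(K_n)$ be an exhaustion, and $K_0:=C_0:=\emptyset$. Suppose that $C_n$ is compact with $Z\cap K_n\sub C_n\sub K_n$, and that $f_n\colon C_n\to Y$ is continuous and agrees with $f$ on $Z\cap K_n$. Together, $f$ and $f_n$ define a continuous map on $(Z\cap K_{n+1})\cup C_n$. Extend it to a continuous map $f_{n+1}$ on a compact neighbourhood $C_{n+1}$ of this set in $K_{n+1}$.

Let $V_n$ be the interior of $C_n$ in $K_n$, and $U:=\bigcup_nC_n$. As $C_n\sub V_{n+1}$, we have $U\cap K_m=\bigcup_{n\geq m}(V_n\cap K_m)$. This is a union of open subsets of $K_m$, on each of which $\bigcup_nf_n$ is continuous. So $U$ is open, and $\bigcup_nf_n$ is a continuous extension of~$f$.\hfill$\Box$\\[3mm]
{\bf Proof of Lemma~\ref{necess}.}
By {\bf\ref{ANE}}, $H$ is an ANE. Its identity component is generated by a connected chart domain, which is $\sigma$-compact. So $H$ is $\sigma$-compact and is covered by countably many chart domains. These are $\MK$-spaces, and every compact subset of $H$ is a finite union of compact subsets of them. Hence $H$ has an ascending cofinal sequence of compact metrizable subsets. Since $H$ is locally compactly generated, it is compactly generated, and the sequence is an exhaustion.

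Let $K$ be a compact subset of an open set $\Omega$ in a Silva space. Cover $K$ by finitely many closed convex subsets of $\Omega$, and intersect them with the closed convex hull of~$K$. We obtain compact, convex, metrizable subsets of $\Omega$ which cover~$K$. By the Hahn--Mazurkiewicz theorem, those which are non-empty are continuous images of $[0,1]$.\hfill$\Box$

\end{document}
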